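# The Whitney extension problem for Zygmund spaces and nonisotropic Nikolskii spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonisotropic Nikolskii spaces $H^\alpha_\infty(\mathbb R^d)$, $\alpha\in\mathbb R^d_+$, which include the Zygmund spaces of all orders. We prove that a function on an arbitrary set $E\subset\mathbb R^d$ extends to a function of this space if and only if its restrictions to subsets of at most $N(d,\alpha)$ points have uniformly bounded extensions. The extension is given by a linear operator whose norm is bounded independently of $E$. An explicit formula for the trace norm is also obtained.

**Keywords:** nonisotropic Nikolskii spaces, Zygmund spaces, extension of functions, finiteness principle, linear extension operator, Lipschitz selection

## Introduction

This paper describes the traces on arbitrary sets of functions from nonisotropic Nikolskii spaces in the uniform metric, and constructs linear operators that extend these traces.

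For $d\in\mathbb N$ and $\alpha\in\mathbb R_+^d$ put $l_j=\min\{m\in\mathbb N:m>\alpha_j\}$. The space $H^\alpha_\infty=H^\alpha_\infty(\mathbb R^d)$ consists of the continuous functions with finite norm
$$
\|F\|=\max\Big(\|F\|_\infty,\ \max_{j=1,\dots,d}\ \sup_{h\ne0}|h|^{-\alpha_j}\|\Delta^{l_j}_{he_j}F\|_\infty\Big).
$$
For $\alpha=(s,\dots,s)$ it is the Hölder space $C^s$ if $s\notin\mathbb N$. If $s\in\mathbb N$, it is the Zygmund space, in which the derivatives of order $s-1$ have second differences $O(|h|)$ (see [1]).

Kudryavtsev [2] constructed linear extension operators for nonisotropic Nikolskii–Besov spaces with $1\le p<\infty$ on domains satisfying a geometric condition. For earlier nonisotropic extension theorems see [3], [4]. Without geometric conditions one meets two questions going back to Whitney [5]: which functions on a set can be extended, and can the extension be made linear?

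We answer both for $p=\infty$ (see 3.1). There are constants $N$ and $C$, depending only on $d$ and $\alpha$, such that the following holds for every $E\subset\mathbb R^d$.

1. **Finiteness principle.** Suppose that the restriction of $f:E\to\mathbb R$ to each subset of at most $N$ points has an extension of norm at most $1$. Then $f$ has an extension of norm at most $C$.
2. **Linearity.** There is a linear extension operator $H^\alpha_\infty|_E\to H^\alpha_\infty$ of norm at most $C$.

For Hölder spaces these statements are theorems of Fefferman [6]–[8]. For the Zygmund space of order $s=1$, the first is due to Shvartsman [9] and the second to Brudnyi and Shvartsman [10]. The problem for higher Zygmund spaces is part of the program of Brudnyi and Shvartsman for the spaces $C^k\Lambda^m_\omega$; see [11], [12]. It was reformulated as a Lipschitz selection problem in [13]. To our knowledge, both questions have remained open for every integer $s\ge2$ when $d\ge2$, as well as for general nonisotropic $\alpha$. The difficulty in the Zygmund case is that the coefficients of degree $s$ of the local approximating polynomials can drift by a bounded amount at every scale, and so have no limit.

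Our proof multiplies together partitions of unity of all scales. This turns the extension problem into a selection problem on a tree, in which polynomials attached to neighbouring boxes of the same size need not be compared. On the tree we choose the drifting coefficients by a Lipschitz selection, and the remaining ones by induction on the number of directions that the data leave free.

Several ideas are borrowed. The sets $\Gamma_\ell$, $\sigma_\ell$ and the use of Helly's theorem are Fefferman's [6], [7], and our frames play the role of his bases. Proposition 2.2.1 is a linear version, for trees, of the Lipschitz selection argument of Fefferman and Shvartsman [14]. Averaging over random partitions was used for Lipschitz extension in [15]. Weighted trees appear in the Sobolev extension problem in [16]–[18].

We do not treat general majorants $\omega$, and our value of $N$ is far from optimal.

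Section 1 passes from functions to polynomial fields on trees, Section 2 solves the selection problem, and Section 3 contains the extension theorem.

## § 1. Notation and auxiliary results

**1.1.** We first fix notation and record two standard facts. For $\beta\in\mathbb Z_+^d$ put $[\beta]=\sum_j\beta_j/\alpha_j$. Unless stated otherwise, $C$ denotes constants depending only on $d$ and $\alpha$.

**Lemma 1.1.1.**

1) Every $F\in H^\alpha_\infty$ is the sum of a uniformly convergent series of smooth functions $u_n$, $n\ge0$, such that
$$
\|\partial^\beta u_n\|_\infty\le C(\beta)\,2^{n([\beta]-1)}\|F\|,\qquad\beta\in\mathbb Z^d_+ .\tag{1.1.1}
$$

2) If smooth functions $u_n$ satisfy $\|\partial^\beta u_n\|_\infty\le M2^{n([\beta]-1)}$ for $\beta=0,l_1e_1,\dots,l_de_d$, then $\|\sum_n u_n\|\le CM$.

*Proof.* 1) Take $\varphi\in C_0^\infty(\mathbb R)$ with integral $1$, and put
$$
K_{n,j}F=F-(-1)^{l_j}\int\varphi(y)\,\Delta^{l_j}_{2^{-n/\alpha_j}ye_j}F\,dy,\qquad K_n=K_{n,1}\cdots K_{n,d}.
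$$
The operator $K_{n,j}$ is a convolution in $x_j$ with a dilate of a fixed smooth compactly supported kernel. Hence $\|F-K_nF\|_\infty\le C2^{-n}\|F\|$ and $\|\partial^\beta K_nG\|_\infty\le C(\beta)2^{n[\beta]}\|G\|_\infty$. It remains to take $u_0=K_0F$ and
$$
u_n=K_nF-K_{n-1}F=K_n(F-K_{n-1}F)-K_{n-1}(F-K_nF).
$$

2) Sum over $n$ the bounds $\|\Delta^{l_j}_{he_j}u_n\|_\infty\le CM\min(2^{-n},|h|^{l_j}2^{n(l_j/\alpha_j-1)})$. $\square$

**Lemma 1.1.2.** Let $X$ be a seminormed space and $T:X\to Y$ a linear surjection. Suppose that $\dim\ker T\le m$ and that the seminorm is a norm on $\ker T$. Then $T$ has a linear right inverse $R$ such that $\|RTx\|\le(m+1)\|x\|$ for all $x\in X$.

*Proof.* An Auerbach basis of $\ker T$ and the Hahn–Banach theorem give a projection $\Pi$ onto $\ker T$ of norm at most $m$. Put $R(Tx)=x-\Pi x$. $\square$

**1.2.** In this subsection we replace functions by polynomial fields on trees.

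Fix a nonnegative $\theta\in C_0^\infty((-1,1))$ with $\sum_{k\in\mathbb Z}\theta(\cdot-k)=1$. Put
$$
\theta_{n,k}(x)=\prod_j\theta(2^{n/\alpha_j}x_j-k_j),\qquad n\ge0,\ k\in\mathbb Z^d .
$$
A *vertex of depth* $n(v)=n$ is a tuple $v=(k_0,\dots,k_n)$ of elements of $\mathbb Z^d$ such that
$$
\theta_v=\theta_{0,k_0}\theta_{1,k_1}\cdots\theta_{n,k_n}\not\equiv0 .
$$
Its parent is $\hat v=(k_0,\dots,k_{n-1})$. The vertices form a forest whose roots are the vertices of depth $0$.

Put $U_v=\{\theta_v>0\}$ and fix $x_v\in U_v$. Then $U_v\subset U_{\hat v}$, and
$$
|x_j-y_j|\le2\cdot2^{-n(v)/\alpha_j},\qquad x,y\in\overline U_v,\tag{1.2.1}
$$
$$
\sum_{n(v)=n}\theta_v=1,\qquad\sum_{u:\,\hat u=v}\theta_u=\theta_v .\tag{1.2.2}
$$
For $m\le l_j$ the Leibniz formula gives
$$
\begin{aligned}
\sum_{n(v)=n}|\partial_j^m\theta_v|&\le\sum_{m_0+\dots+m_n=m}\frac{m!}{m_0!\cdots m_n!}\prod_{i=0}^n\sum_k|\partial_j^{m_i}\theta_{i,k}|\\
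&\le\Big(C\sum_{i=0}^n2^{i/\alpha_j}\Big)^m\le C2^{nm/\alpha_j}.
\end{aligned}\tag{1.2.3}
$$
Here it is essential that the factors with $m_i=0$ are exactly equal to $1$.

Let
$$
V=\operatorname{span}\{x^\beta:[\beta]\le1\},\qquad V^0=\operatorname{span}\{x^\beta:[\beta]<1\}.
$$
Put $\kappa=\dim V$, $\kappa_0=\dim V^0$, $\kappa_1=\kappa-\kappa_0$, and $\eta=\min\{1-[\beta]:[\beta]<1\}>0$. For $P\in V$ define
$$
|P|_v=\max_{[\beta]\le1}2^{n(v)(1-[\beta])}|\partial^\beta P(x_v)|,\qquad
J_vP=\sum_{[\beta]<1}\frac{\partial^\beta P(x_v)}{\beta!}(x-x_v)^\beta .
$$
The derivatives $\partial^\beta P$ with $[\beta]=1$ are constants. They form a vector $\pi P$ in the space $Z=\mathbb R^{\kappa_1}$, which we equip with the maximum norm. The map $J_v$ is a projection of $V$ onto $V^0$, and
$$
|P|_v=\max(|J_vP|_v,|\pi P|),\qquad|P-J_vP|_v=|\pi P| .
$$

By Taylor's formula and (1.2.1), replacing $x_v$ by any point of $\overline U_v$ changes $|P|_v$ by at most a factor $C$. In particular,
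$$
|\partial^\beta P(x)|\le C2^{n(v)([\beta]-1)}|P|_v,\qquad x\in\overline U_v .\tag{1.2.4}
$$
Let $u$ be $v$ or a descendant of $v$, and let $i=n(u)-n(v)$. Using the point $x_u$ in both norms and comparing the weights, we get
$$
|P|_v\le C|P|_u,\qquad|P|_u\le C2^i|P|_v,\qquad|J_uP|_v\le C|P|_v\qquad(P\in V),\tag{1.2.5}
$$
$$
|P|_v\le C2^{-\eta i}|P|_u\qquad(P\in V^0).\tag{1.2.6}
$$

A *field* is a family $P=(P_v)$ indexed by vertices. For a $V$-valued field put $\|P\|_*=\sup_v|P_v-P_{\hat v}|_v$, where $P_{\hat v}=0$ if $v$ is a root of the forest.

**Proposition 1.2.1.**

1) For every $F\in H_\infty^\alpha$ there is a field $P$ such that $\|P\|_*\le C\|F\|$ and $|F-P_v|\le C2^{-n(v)}\|F\|$ on $U_v$ for all $v$.

2) If $\|P\|_*<\infty$, then the functions $\sum_{n(v)=n}\theta_vP_v$ converge uniformly, as $n\to\infty$, to
$$
\mathcal SP=\sum_v\theta_v(P_v-P_{\hat v}),
$$
and $\|\mathcal SP\|\le C\|P\|_*$.

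*Proof.* 1) Let $\|F\|=1$ and $F_n=u_0+\dots+u_n$, with $u_n$ from Lemma 1.1.1. For $n(v)=n$, let $P_v$ consist of the terms with $[\beta]\le1$ of the Taylor expansion of $F_n$ at $x_v$.

If $[\mu]>1$, then summing (1.1.1) gives $\|\partial^\mu F_n\|_\infty\le C(\mu)2^{n([\mu]-1)}$. For $[\beta]\le1$, expand $\partial^\beta F_n$ at $x_v$ to an order greater than $\max_j\alpha_j$. The terms containing $\partial^\mu F_n$ with $[\mu]\le1$ add up to $\partial^\beta P_v$. The other terms and the remainder are estimated by the last inequality and (1.2.1). Thus
$$
|\partial^\beta(F_n-P_v)|\le C2^{n([\beta]-1)}\quad\text{on }U_v .
$$
For $\beta=0$ this gives the estimate of $F-P_v$. If $\hat u=v$, then
$$
\partial^\beta(P_u-P_v)(x_u)=\partial^\beta u_{n+1}(x_u)+\partial^\beta(F_n-P_v)(x_u),
$$
so $|P_u-P_v|_u\le C$. At the roots we use (1.1.1) with $n=0$.

2) Put $u_n=\sum_{n(v)=n}\theta_v(P_v-P_{\hat v})$. By (1.2.2), $u_0+\dots+u_n=\sum_{n(v)=n}\theta_vP_v$. By (1.2.3) and (1.2.4), part 2) of Lemma 1.1.1 applies with $M=C\|P\|_*$. $\square$

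## § 2. Linear selections on trees

**2.1.** Here we state the selection problem.

Let $\mathcal T$ be a tree with root $o$, and let $W$ be a finite-dimensional space. Suppose that every vertex $v$ carries a norm $|\cdot|_v$ on $W$, with unit ball $B_v$. Denote by $\overline{uv}$ the set of vertices of the path joining $u$ and $v$, endpoints included. Put
$$
\rho(u,v)=\operatorname{card}\overline{uv},\qquad B(u,v)=\sum_{w\in\overline{uv}}B_w .
$$

A *system of length $L$ with constant $A\ge1$* is a family of compact convex symmetric sets
$$
\sigma_0(v)\supset\sigma_1(v)\supset\dots\supset\sigma_L(v)\supset B_v
$$
such that
$$
\sigma_{\ell+1}(v)\subset A\big(\sigma_\ell(u)+B(u,v)\big)\qquad(u,v\in\mathcal T,\ \ell<L).\tag{2.1.1}
$$
For a $W$-valued field $a$ define the seminorms
$$
\langle a\rangle_\ell=\inf\{M:\ a_v-a_u\in M(\sigma_\ell(u)+B(u,v))\text{ for all }u,v\}.
$$
They are nondecreasing in $\ell$, vanish on constant fields, and do not increase under restriction to a subtree.

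A *selection operator from level $\ell$ to level $\ell'$ with bound $C$* is a linear map of fields $a\mapsto P$ such that $P_o=a_o$ and, whenever $\langle a\rangle_\ell\le1$,
$$
|P_v-P_{\hat v}|_v\le C\quad(v\ne o),\qquad P_v-a_v\in C\sigma_{\ell'}(v)\quad(v\in\mathcal T).
$$

We shall use two remarks repeatedly. First, by (2.1.1),
$$
b_v-a_v\in M\sigma_{\ell+1}(v)\text{ for all }v\quad\Longrightarrow\quad\langle b\rangle_\ell\le\langle a\rangle_\ell+(A+1)M.\tag{2.1.2}
$$

Second, apply Lemma 1.1.2 to the addition map $W\times W\to W$, where $W\times W$ has the unit ball $\sigma_\ell(v)\times B(o,v)$. This splits $a_v-a_o$ linearly into two parts. We obtain a linear map $a\mapsto a^\circ$ such that $a_o^\circ=0$ and, whenever $\langle a\rangle_\ell\le1$,
$$
a^\circ_v\in C\,B(o,v),\qquad a_v-a_o-a_v^\circ\in C\sigma_\ell(v).\tag{2.1.3}
$$
The constant in (2.1.3) depends only on $\dim W$.

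**2.2.** In this subsection all the norms coincide with one norm $|\cdot|$, whose unit ball is $B$. Thus $B(u,v)=\rho(u,v)B$. Constants depend only on $m=\dim W$ and $A$.

**Proposition 2.2.1.** Every system of length $L=3m$ has a selection operator from level $L$ to level $0$ with bound $C(m,A)$.

*Proof.* We use induction on $m$, the case $m=0$ being trivial. In the estimates we assume that $\langle a\rangle_L\le1$.

*Step 1. A local operator.* Let $h\in\sigma_{L-1}(v)$, $|h|\ge 2A$. Let $\mathcal T'$ consist of $v$ and its descendants $u$ with $\rho(v,u)\le|h|/(2A)$. We construct a selection operator on $\mathcal T'$.

Choose a functional $\varphi$ of norm $1$ with $\varphi(h)=|h|$, and put $W'=\ker\varphi$. For $u\in\mathcal T'$, (2.1.1) gives $h_u\in A\sigma_{L-2}(u)$ with $|h_u-h|\le|h|/2$. The projection
$$
\Pi_ux=x-\frac{\varphi(x)}{\varphi(h_u)}\,h_u
$$
onto $W'$ has norm at most $4$. If $u,w\in\mathcal T'$, then $\rho(u,w)\le|h|/A$. Therefore
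$$
|x|\le M\rho(u,w)\quad\Longrightarrow\quad x-\Pi_ux\in2M\sigma_{L-2}(u).\tag{2.2.1}
$$

Put $\sigma'_\ell=\sigma_\ell\cap W'$ and $B'=B\cap W'$. Write an element $s+x$ of $W'$ as $(s+x-\Pi_ux)+\Pi_ux$. Then (2.2.1) shows that, for $\ell\le L-2$,
$$
W'\cap\big(\sigma_\ell(u)+\rho(u,w)B\big)\subset4\big(\sigma_\ell'(u)+\rho(u,w)B'\big).\tag{2.2.2}
$$
Hence the sets $\sigma'_\ell$ form a system on $\mathcal T'$ with constant $4A$.

Apply (2.1.3) with root $v$ and $\ell=L$, and put $a'_u=\Pi_ua_u^\circ$. By (2.2.1),
$$
a_u'-(a_u-a_v)\in C\sigma_{L-2}(u).
$$
By (2.1.2) and (2.2.2), $\langle a'\rangle_{L-3}\le C$ with respect to the system $\sigma'$. The induction hypothesis now gives a field $P'$, and $a\mapsto a_v+P'$ is the required operator.

*Step 2. The choice of scales.* Put
$$
R(u)=\max_{x\in\sigma_{L-1}(u)}|x|,\qquad r(v)=\inf_u\big(R(u)+\rho(u,v)-1\big),\qquad q(v)=\Big\lceil\frac{r(v)}{16A}\Big\rceil .
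$$
Then $1\le q(v)\le r(v)\le R(v)$, and $r$ is $1$-Lipschitz for the graph distance $\rho-1$. By (2.1.1),
$$
\sigma_L(v)\subset2Ar(v)B.\tag{2.2.3}
$$

For each $v$ there is a selection operator $a\mapsto P^v$ on the subtree formed by $v$ and its descendants $w$ with $\rho(v,w)\le4q(v)$. Indeed, if $r(v)\ge16A$, then $4q(v)\le R(v)/(2A)$, and Step 1 applies. Otherwise $q(v)=1$, and the constant field $P_w^v=a_v$ will do, since $a_v-a_w\in5\sigma_L(w)$.

Mark the root. Whenever $v$ is marked, mark its descendants at graph distance $q(v)$, and call them its successors. If $u$ is a successor of $v$, then $|r(u)-r(v)|\le q(v)$. Consequently
$$
q(u)\le2q(v),\qquad r(v)\le3r(u)\le48Aq(u).\tag{2.2.4}
$$

*Step 3. Blending.* Up to distance $q(o)$ from the root, put $P=P^o$. Let $u$ be a successor of $v$, and let $w$ be $u$ or a descendant of $u$, at distance $i\le q(u)$ from $u$. Put
$$
P_w=\Big(1-\frac i{q(u)}\Big)P_w^v+\frac i{q(u)}P_w^u .
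$$
Both fields are defined at $w$, by (2.2.4). The definitions agree at the marked vertices. By convexity, $P_w-a_w\in C\sigma_0(w)$.

Since $a_u-a_v\in\sigma_L(v)+\rho(u,v)B$, (2.2.3) and (2.2.4) give
$$
|P^u_w-P_w^v|\le|a_u-a_v|+Cq(v)\le Cq(u).
$$
The weights change by $1/q(u)$ along each edge, so the increments of $P$ are bounded by $C$. All the steps are linear in $a$. $\square$

**2.3.** We now turn to the norms of 1.2. Let $\mathcal T$ be one tree of the forest constructed there, let $W=V$, and fix a system with constant $A=2$ and length
$$
L=3(\kappa_0+1)(\kappa_1+1).
$$
Constants again depend only on $d$ and $\alpha$.

If $\hat u=v$, then $B(u,v)\subset CB_u\subset C\sigma_L(u)$ by (1.2.5). So, for $j\ge1$ and $\langle a\rangle_j\le1$,
$$
P-a_v\in M\sigma_j(v)\quad\Longrightarrow\quad P-a_u\in C(M+1)\sigma_{j-1}(u).\tag{2.3.1}
$$

We equip $\mathbb R^k$ with the $l_1$-norm. A *$k$-frame of level $\ell$ and strength $K\ge2$* at a vertex $v$ is a tuple $h_1,\dots,h_k\in\sigma_\ell(v)$ such that
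$$
|\pi h_i|\le1,\qquad|Hc|_v\ge K|c|\quad(c\in\mathbb R^k),\qquad\text{where }Hc=\sum_ic_ih_i .
$$
These conditions imply $|J_vHc|_v\ge K|c|$, so $k\le\kappa_0$. Every vertex has the empty frame.

Let $o$ now denote any vertex that has such a frame, and let $\mathcal T_o$ be the subtree rooted at $o$. For $u,v\in\mathcal T_o$ put $t(v)=\rho(o,v)$, and let $u\wedge v$ be the last common ancestor.

The Hahn–Banach theorem gives a linear map $\xi:V^0\to\mathbb R^k$ with $\xi J_oHc=c$ and $|\xi P|\le kK^{-1}|P|_o$. Put $\xi_v=\xi J_v$. If $w=u\wedge v$, then by (1.2.6) and (1.2.5),
$$
|J_uP|_o\le C2^{-\eta t(w)}|J_uP|_w\le C2^{-\eta t(w)}|P|_v .
$$
Hence
$$
|\xi_uP|\le CK^{-1}2^{-\eta t(u\wedge v)}|P|_v .\tag{2.3.2}
$$
Applying this to $P-J_vP$, we get
$$
|(\xi_u-\xi_v)P|\le CK^{-1}2^{-\eta t(u\wedge v)}|\pi P| .\tag{2.3.3}
$$
Summing (2.3.2) along the path $\overline{ou}$, and using (2.3.3) with $v=o$, we also obtain
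$$
|\xi_ub|\le CK^{-1}\quad(b\in B(o,u)),\qquad|\xi_uHc-c|\le CK^{-1}|c| .\tag{2.3.4}
$$

The next lemma selects the components $\pi P_v$.

**Lemma 2.3.1.** There is a constant $K_*\ge2$ with the following property. Let the frame at $o$ have strength $K\ge K_*$ and level $\ell\ge3\kappa_1+3$. Put $\ell'=\ell-2-3\kappa_1$. Then there is a linear map $a\mapsto G$ of fields on $\mathcal T_o$ such that $G_o=a_o$ and, whenever $\langle a\rangle_{\ell-1}\le1$,
$$
\xi_v(G_v-a_o)=0,\qquad G_v-a_v\in C\sigma_{\ell'}(v),\qquad|\pi(G_v-G_{\hat v})|\le C\quad(v\neq o).\tag{2.3.5}
$$
The constants do not depend on $K$.

*Proof.* By (2.1.1), for each $u\in\mathcal T_o$ we can write $h_i=h_{i,u}+b_{i,u}$ with $h_{i,u}\in2\sigma_{\ell-1}(u)$ and $b_{i,u}\in2B(o,u)$. By (2.3.4), the matrix with columns $\xi_uh_{i,u}$ is within $C/K$ of the identity.

Choose $K_*$ so that both this distance and the quantity $CK^{-1}$ in (2.3.4) are at most $1/2$. Multiplying by the inverse matrix, we obtain linear maps $H_u:\mathbb R^k\to V$ such that
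$$
\xi_uH_uc=c,\qquad H_uc\in C|c|\sigma_{\ell-1}(u),\qquad|\pi H_uc|\le Ct(u)|c| .\tag{2.3.6}
$$

For $j\le\ell-1$ put
$$
\Omega_j(v)=\{P\in\sigma_j(v):\ \xi_vP=0,\ |\pi P|\le t(v)\},\qquad\tau_j(v)=\pi\Omega_j(v).
$$
Each $\tau_j(v)$ contains the unit ball $B_Z$ of $Z$, because $B_v\cap\ker J_v\subset\Omega_j(v)$.

*Claim.* Suppose that
$$
\xi_vP=\xi_uP^*=0,\qquad|\pi P|\le t(v),\qquad|\pi P^*|\le t(u),\qquad P-P^*\in\sigma_j(u)+B(u,v).
$$
Then, with $\rho=\rho(u,v)$,
$$
\pi(P-P^*)\in C\big(\tau_j(u)+\rho B_Z\big).\tag{2.3.7}
$$

To prove this, put $t=t(u\wedge v)$. If $\rho>t$, then $t(u),t(v)\le2\rho$, and (2.3.7) is immediate.

Let $\rho\le t$, so that $t\le t(u),t(v)\le2t$. Write $P-P^*=s+b$ with $s\in\sigma_j(u)$ and $b\in B(u,v)$. By (2.3.2) and (2.3.3), the vector
$$
c=\xi_us=(\xi_u-\xi_v)P-\xi_ub
$$
satisfies $|c|\le Ct2^{-\eta t}$. By (2.3.6), $H_uc\in C\sigma_j(u)$ and $|\pi H_uc|\le Ct^22^{-\eta t}\le C$. Therefore $s-H_uc\in C\Omega_j(u)$. The identity
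$$
\pi(P-P^*)=\pi(s-H_uc)+\pi H_uc+\pi b
$$
proves the claim.

Taking $P^*=0$ in the claim and using (2.1.1), we see that the sets $\tau_j$ form a system in $Z$, with a fixed norm and with constant $C$.

Now let $\langle a\rangle_{\ell-1}\le1$. Take $a^\circ$ from (2.1.3) at level $\ell-1$, and put
$$
g_v=a^\circ_v-H_v\xi_va_v^\circ .
$$
By (2.3.4), $|\xi_va^\circ_v|\le C$. Hence
$$
g_o=0,\qquad\xi_vg_v=0,\qquad|\pi g_v|\le Ct(v),\qquad g_v-(a_v-a_o)\in C\sigma_{\ell-1}(v).
$$
By (2.1.2), $\langle g\rangle_{\ell-2}\le C$. The claim, applied to $g_v/C$ and $g_u/C$, gives $\langle\pi g\rangle_{\ell-2}\le C$ with respect to the system $\tau$.

Apply Proposition 2.2.1 to the levels $\ell',\dots,\ell-2$ of this system. It gives a $Z$-valued field $z$, linear in $a$, such that
$$
z_o=0,\qquad|z_v-z_{\hat v}|\le C,\qquad z_v-\pi g_v\in C\tau_{\ell'}(v).
$$
Apply Lemma 1.1.2 to $\pi:\ker\xi_v\to Z$, where $\ker\xi_v$ has the unit ball $\Omega_{\ell'}(v)$. This lifts $z_v-\pi g_v$ linearly to an element $s_v\in C\Omega_{\ell'}(v)$. The field $G_v=a_o+g_v+s_v$ satisfies (2.3.5). $\square$

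As long as no larger frame appears, the increments of $G$ can be made bounded by a correction along the given frame.

**Lemma 2.3.2.** There is a constant $C_*\ge1$ with the following property. In the setting of Lemma 2.3.1, let $K'\ge2$ and $K\ge C_*K'$. Let $\mathcal R$ be the set of $u\in\mathcal T_o$ such that no vertex of $\overline{ou}\setminus\{o\}$ has a $(k+1)$-frame of level $\ell'-1$ and strength $K'$. Then there is a linear map $a\mapsto(P_v)_{v\in\mathcal R}$ such that $P_o=a_o$ and, whenever $\langle a\rangle_{\ell-1}\le1$,
$$
P_v-a_v\in C\sigma_{\ell'}(v),\qquad|P_v-P_{\hat v}|_v\le CK'\quad(v\ne o).
$$

*Proof.* Let $a^i$ be the field equal to $h_i$ at $o$ and to $0$ elsewhere. By (2.1.2), $\langle a^i\rangle_{\ell-1}\le3$. Let $G^i$ be its image under the map of Lemma 2.3.1, and put $\widetilde H_vc=\sum_ic_iG_v^i$. By (2.3.5), $\xi_v\widetilde H_v=\xi_vH$. Together with (2.3.4) and (2.3.5), this gives
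$$
\widetilde H_vc\in C|c|\sigma_{\ell'}(v),\qquad|\pi\widetilde H_vc|\le Ct(v)|c|,\qquad|c|\le2|\xi_v\widetilde H_vc| .\tag{2.3.8}
$$

Let $\langle a\rangle_{\ell-1}\le1$, and let $G$ be the image of $a$. Fix $u\in\mathcal R\setminus\{o\}$, and put $v=\hat u$, $t=t(u)$, $\Delta=G_u-G_v$. By (2.3.5),
$$
\xi_u\Delta=(\xi_v-\xi_u)(G_v-a_o),\qquad|\pi(G_v-a_o)|\le Ct .
$$
Using (2.3.1) and (2.3.3), we find that
$$
\Delta\in C\sigma_{\ell'-1}(u),\qquad|\pi\Delta|\le C,\qquad|\xi_u\Delta|\le CK^{-1}t2^{-\eta t}.\tag{2.3.9}
$$

For a suitable constant $C_1$, the $k+1$ polynomials
$$
\frac{\Delta}{C_1},\ \frac{G^1_u}{C_1t},\ \dots,\ \frac{G^k_u}{C_1t}
$$
belong to $\sigma_{\ell'-1}(u)$, and their images under $\pi$ have norm at most $1$. Since $u\in\mathcal R$, they do not form a frame of strength $K'$. So there are $c_0\in\mathbb R$ and $c\in\mathbb R^k$ such that
$$
|c_0|+|c|=1,\qquad|c_0\Delta+t^{-1}\widetilde H_uc|_u<C_1K'.
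$$
Apply $\xi_u$ to the polynomial on the left. By (2.3.2), (2.3.8) and (2.3.9),
$$
|c|\le CK'K^{-1}t^22^{-\eta t}\le CK'/K .
$$
Choose $C_*$ so that the last quantity is at most $1/2$. Then $|c_0|\ge1/2$. Hence $\Delta$ lies within $2C_1K'$ of the subspace $\widetilde H_u\mathbb R^k$ in the norm $|\cdot|_u$.

Apply Lemma 1.1.2 to the quotient map by this subspace. We obtain a decomposition, linear in $a$,
$$
G_u-G_v=\widetilde H_um_u+e_u,\qquad|e_u|_u\le CK',\qquad|m_u|\le Ct2^{-\eta t}.\tag{2.3.10}
$$
The last bound follows from $|m_u|\le2|\xi_u\Delta|+2|\xi_ue_u|$ and $K'\le K$.

Applying (2.3.10) to the fields $a^i/3$, we likewise obtain linear maps $M_u:\mathbb R^k\to\mathbb R^k$ and $E_u:\mathbb R^k\to V$, independent of $a$, such that
$$
\widetilde H_u-\widetilde H_v=\widetilde H_uM_u+E_u,\qquad|E_uc|_u\le CK'|c|,\qquad|M_uc|\le Ct2^{-\eta t}|c| .
$$

Define recursively $c_o=0$ and $c_u=c_v-m_u-M_uc_v$, and put
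$$
P_u=G_u+\widetilde H_uc_u .
$$
We have $1+|c_u|\le(1+|c_v|)(1+Ct2^{-\eta t})$, and the series $\sum_tt2^{-\eta t}$ converges. Therefore $|c_u|\le C$ on $\mathcal R$. By (2.3.5) and (2.3.8), $P_u-a_u\in C\sigma_{\ell'}(u)$. Finally,
$$
P_u-P_v=(G_u-G_v)+(\widetilde H_u-\widetilde H_v)c_v+\widetilde H_u(c_u-c_v)=e_u+E_uc_v ,
$$
so $|P_u-P_v|_u\le CK'$. $\square$

**Proposition 2.3.3.** The system has a selection operator from level $L-1$ to level $0$ with bound $C(d,\alpha)$.

*Proof.* For $0\le k\le\kappa_0+1$ put
$$
\ell_k=3(\kappa_0+1-k)(\kappa_1+1),\qquad K_k=K_*C_*^{\,\kappa_0+1-k}.
$$
We prove the following statement by downward induction on $k$.

*If a vertex $o$ has a $k$-frame of level $\ell_k$ and strength $K_k$, then there is a selection operator on $\mathcal T_o$ from level $\ell_k-1$ to level $0$, with a bound depending only on $d$ and $\alpha$.*

For $k=\kappa_0+1$ there are no frames, and there is nothing to prove.

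Let $k\le\kappa_0$ and $\langle a\rangle_{\ell_k-1}\le1$. Apply Lemma 2.3.2 with $\ell=\ell_k$, $K=K_k$ and $K'=K_{k+1}$. Note that $\ell'-1=\ell_{k+1}$. This defines $P$ on $\mathcal R$.

The complement of $\mathcal R$ in $\mathcal T_o$ is a disjoint union of subtrees $\mathcal T_u$, where $\hat u\in\mathcal R$ and $u$ has a $(k+1)$-frame of level $\ell_{k+1}$ and strength $K_{k+1}$. On such a subtree put
$$
\tilde a_u=P_{\hat u},\qquad\tilde a_w=a_w\quad(w\ne u).
$$
By (2.3.1), $\tilde a_u-a_u\in C\sigma_{\ell_{k+1}}(u)$. So $\langle\tilde a\rangle_{\ell_{k+1}-1}\le C$ by (2.1.2).

Define $P$ on $\mathcal T_u$ by applying the induction hypothesis to $\tilde a$. Then $P_u=P_{\hat u}$, so the edge entering $\mathcal T_u$ carries no increment. The other estimates follow from Lemma 2.3.2 and the induction hypothesis. The whole construction is linear in $a$.

The case $k=0$, at the root of $\mathcal T$, is the proposition. $\square$

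## § 3. Extension of functions from arbitrary sets

**3.1.** In this subsection we prove the main result. We allow the data to be inexact.

Let $E\subset\mathbb R^d$ and $\varepsilon:E\to[0,\infty)$. For $f:E\to\mathbb R$ and $S\subset E$ put
$$
\|f\|_S=\inf\{M:\ \text{there is }F\in H_\infty^\alpha\text{ with }\|F\|\le M\text{ and }|F-f|\le M\varepsilon\text{ on }S\}.
$$
Put
$$
\|f\|^{(N)}=\sup\{\|f\|_S:\ S\subset E,\ \operatorname{card}S\le N\}.
$$
For $\varepsilon=0$ the quantity $\|f\|_E$ is the trace norm.

**Theorem 3.1.1.** Let $d\in\mathbb N$ and $\alpha\in\mathbb R^d_+$, and put
$$
N=(\kappa+1)^{3(\kappa_0+1)(\kappa_1+1)+1}.
$$
There is a constant $C(d,\alpha)$ with the following property. For all $E$ and $\varepsilon$ there is a linear map
$$
T:\ Y=\{f:\|f\|^{(N)}<\infty\}\to H^\alpha_\infty(\mathbb R^d)
$$
such that
$$
\|Tf\|\le C\|f\|^{(N)},\qquad|Tf(x)-f(x)|\le C\|f\|^{(N)}\varepsilon(x)\quad(x\in E).\tag{3.1.1}
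$$
In particular, $\|f\|^{(N)}\le\|f\|_E\le C\|f\|^{(N)}$.

*Proof.* Let $L$ be as in 2.3, so that $N=(\kappa+1)^{L+1}$. Fix one tree $\mathcal T$ of the forest, with root $o$.

Call a field $P$ on $\mathcal T$ *$(f,S,M)$-admissible* if $\|P\|_*\le M$ and
$$
|P_w(x)-f(x)|\le M\big(2^{-n(w)}+\varepsilon(x)\big)\qquad(w\in\mathcal T,\ x\in S\cap U_w).
$$
These fields form a convex set, compact in the product topology. Hence their values at $v$ form a compact convex set $\Gamma(v,f,S,M)\subset V$. Put
$$
\Gamma_\ell(v,f,M)=\bigcap_{\operatorname{card}S\le(\kappa+1)^\ell}\Gamma(v,f,S,M).
$$
These sets decrease with $\ell$, increase with $M$, and are homogeneous in $(f,M)$. Moreover,
$$
\Gamma_\ell(v,f,M)\pm\Gamma_\ell(v,f',M')\subset\Gamma_\ell(v,f\pm f',M+M').\tag{3.1.2}
$$

We apply Helly's theorem in $V$ twice. First, let $M>C\|f\|^{(N)}$. By Proposition 1.2.1, an $(f,S,M)$-admissible field exists whenever $\operatorname{card}S\le N$. So any $\kappa+1$ of the sets defining $\Gamma_L(v,f,M)$ have a common point, and
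$$
\Gamma_L(v,f,M)\ne\varnothing .\tag{3.1.3}
$$

Second, let $Q\in\Gamma_{\ell+1}(v,f,M)$ and $u\in\mathcal T$. Consider the sets
$$
\Gamma(u,f,S,M)\cap\big(Q+MB(u,v)\big),\qquad\operatorname{card}S\le(\kappa+1)^\ell .
$$
Given $\kappa+1$ of them, take a field that is admissible for the union of the corresponding sets $S$ and equals $Q$ at $v$. Its value at $u$ belongs to all of them. Therefore
$$
\Gamma_{\ell+1}(v,f,M)\subset\Gamma_\ell(u,f,M)+MB(u,v).\tag{3.1.4}
$$
It follows that the sets
$$
\sigma_\ell(v)=\Gamma_\ell(v,0,1)+B_v,\qquad0\le\ell\le L,
$$
form a system with constant $2$. This system does not depend on $f$.

For each $v$, consider the pairs $(f,Q)\in Y\times V$ for which the seminorm
$$
\inf\{M:Q\in\Gamma_L(v,f,M)\}
$$
is finite. By (3.1.3), the map $(f,Q)\mapsto f$ sends these pairs onto $Y$. The seminorm is a norm on the kernel of this map, since $\Gamma_L(v,0,1)$ is bounded. Lemma 1.1.2 gives a linear map $f\mapsto a_v(f)$ such that
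$$
a_v(f)\in\Gamma_L(v,f,M)\qquad\text{for every }M>C\|f\|^{(N)}.
$$
Fix such an $M$. By (3.1.4) and (3.1.2),
$$
a_v-a_u\in2M\,\Gamma_{L-1}(u,0,1)+MB(u,v),
$$
so $\langle a(f)\rangle_{L-1}\le2M$.

Let $P(f)$ be the image of $a(f)$ under the operator of Proposition 2.3.3. Since $P_o=a_o\in MB_o$, we have $\|P\|_*\le CM$. Also $P_v-a_v\in CM\sigma_0(v)$.

Let $x\in E\cap U_v$. Taking $S=\{x\}$ in the definitions and using (1.2.4), we get
$$
|a_v(x)-f(x)|\le M\big(2^{-n(v)}+\varepsilon(x)\big),\qquad|Q(x)|\le C\big(2^{-n(v)}+\varepsilon(x)\big)\quad(Q\in\sigma_0(v)).
$$
Consequently
$$
|P_v(x)-f(x)|\le CM\big(2^{-n(v)}+\varepsilon(x)\big),\qquad x\in E\cap U_v .\tag{3.1.5}
$$

Carry out this construction on every tree of the forest, and put $Tf=\mathcal SP(f)$. The map $T$ is linear. By Proposition 1.2.1, $\|Tf\|\le CM$. By (1.2.2) and (3.1.5), for $x\in E$,
$$
|Tf(x)-f(x)|=\lim_{n\to\infty}\Big|\sum_{n(v)=n}\theta_v(x)\big(P_v(x)-f(x)\big)\Big|\le CM\varepsilon(x).
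$$
Letting $M$ decrease to $C\|f\|^{(N)}$, we obtain (3.1.1). $\square$

Taking $\varepsilon=0$ gives the result announced in the introduction.

**Corollary.** For every $\alpha\in\mathbb R^d_+$ the space $H^\alpha_\infty(\mathbb R^d)$ satisfies the finiteness principle. Its trace on any set, in particular on any domain, admits a linear extension operator of norm at most $C(d,\alpha)$. This includes the Zygmund spaces of all orders in all dimensions.

**3.2.** We conclude with a formula for the trace norm that does not mention extensions. For a finitely supported function $\mu$ on $\mathbb R^d$ put
$$
\Phi(\mu)=\sum_v\sum_{[\beta]\le1}\frac{2^{n(v)([\beta]-1)}}{\beta!}\Big|\sum_x\mu(x)\,\theta_v(x)\,(x-x_v)^\beta\Big| .
$$
The series converges by (1.2.1) and (1.2.2).

**Theorem 3.2.1.** Let $\varepsilon=0$, and let $N$ be as in Theorem 3.1.1. For every $E\subset\mathbb R^d$ and every $f:E\to\mathbb R$,
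$$
\|f\|_E\asymp\sup\Big\{\Big|\sum_x\mu(x)f(x)\Big|:\ \operatorname{supp}\mu\subset E,\ \operatorname{card}\operatorname{supp}\mu\le N,\ \Phi(\mu)\le1\Big\},
$$
with constants depending only on $d$ and $\alpha$.

*Proof.* The field in part 1) of Proposition 1.2.1 satisfies $\mathcal SP=F$. Together with part 2), this shows that
$$
\sup_{\|F\|\le1}\sum_x\mu(x)F(x)\asymp\sup_{\|P\|_*\le1}\sum_x\mu(x)\,\mathcal SP(x).
$$
On the right, the increments $P_v-P_{\hat v}$ range independently over the balls $B_v$. So the supremum equals $\Phi(\mu)$.

By duality in the finite-dimensional space $\mathbb R^S$, for every finite $S\subset E$,
$$
\|f\|_S\asymp\sup\Big\{\Big|\sum_x\mu(x)f(x)\Big|:\ \operatorname{supp}\mu\subset S,\ \Phi(\mu)\le1\Big\}.
$$
It remains to take the supremum over $\operatorname{card}S\le N$ and apply Theorem 3.1.1. $\square$
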